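\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\setcounter{tocdepth}{1}
\title[Quantitative differentiability in high dimensions]{Quantitative differentiability in high dimensions and Bourgain's discretization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Bourgain's discretization theorem admits no polynomial bound. For $2<p\le\infty$ and $d$ large, there is a Banach space in which every $\exp(-d^{c})$-net of the unit ball of $\ell_p^d$ embeds with distortion $d^c$ times smaller than $\ell_p^d$ itself does. For uniformly convex targets, which include these examples when $p<\infty$, nets of mesh $\exp(-d^C)$ always suffice. We also construct $1$-Lipschitz maps between Euclidean spaces, defined on $\R^d$, which are far from affine in the uniform norm on every ball with radius between $\exp(-\exp(d^c))$ and $1$.
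\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

By Rademacher's theorem, a Lipschitz function is nearly affine on small balls around a typical point. The theorem does not say how small these balls must be. To make the question precise, let $X$ be a $d$-dimensional normed space with closed unit ball $B_X$, let $Y$ be a Banach space, and for $f:X\to Y$ put
\[
\Omega_f^q(x,r):=\inf_{A\text{ affine}}\left(\fint_{B(x,r)}\left(\frac{\|f(y)-A(y)\|}{r}\right)^q dy\right)^{1/q},
\]
with a supremum in place of the average if $q=\infty$. For real valued Lipschitz functions, $d\ge3$ and $1\le q<2d/(d-2)$, Dorronsoro's theorem \cite{Do} implies that $\Omega_f^q(x,r)^2\,dx\,dr/r$ is a Carleson measure. Thus, on average, only boundedly many dyadic scales are bad. David and Semmes \cite{DS} proved the same on uniformly rectifiable sets, and Azzam, Mourgoglou and Villa \cite{AMV} obtained $L^p$ estimates for Sobolev functions on these sets.

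In these results $d$ is fixed. For vector valued maps the number of bad scales must grow with $d$. For instance, $x\mapsto(2^{-j}\sin(2^jx_j))_{j=1}^d$ is $1$-Lipschitz on $\ell_2^d$, and it has about $d$ bad scales at every point. This article concerns the rate of growth, which is measured by two well known moduli.

The first comes from the use of differentiation to turn a bi-Lipschitz embedding into a linear one. For a metric space $M$, let $c_Y(M)$ be the infimum of the distortions $\Lip(f)\Lip(f^{-1})$ of embeddings $f:M\to Y$. A $\delta$-net is a maximal $\delta$-separated subset. For $0<\ve<1$, the \emph{discretization modulus} $\delta_{X\hookrightarrow Y}(\ve)$ is the supremum of those $\delta\in(0,1)$ for which
\[
c_Y(\NN)\ge(1-\ve)\,c_Y(X)\quad\text{for every $\delta$-net $\NN$ of $B_X$.}
\]
The following is a quantitative form of Ribe's rigidity theorem \cite{R1}.

\begin{theorem}[Bourgain \cite{Bo}; see \cite{GNS}]\label{t:bourgain}
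If $\dim X=d$ and $\dim Y=\infty$, then $\delta_{X\hookrightarrow Y}(\ve)\ge\exp(-(d/\ve)^{Cd})$, where $C$ is an absolute constant.
\end{theorem}

Giladi, Naor and Schechtman \cite{GNS} proved that $\delta_{X\hookrightarrow L_p}(\ve)\gtrsim\ve^2d^{-5/2}$ for $1\le p<\infty$. Bourgain's discretization problem asks for the true size of the modulus, and in particular whether a bound polynomial in $d$ holds for every target; see \cite{GNS,LN,HN}. Our main result is that it does not.

\begin{maintheorem}\label{t:A}
Let $2<p\le\infty$ and $c=\frac1{25}(\frac12-\frac1p)^2$. For every sufficiently large $d$ there is $k<d$ such that the spaces
\[
X=\ell_p^d\quad\text{and}\quad Y=\ell_p^{d-k}\oplus_p\ell_2
\]
have the following property. Every $\exp(-d^c)$-separated set $\NN\subset B_X$ satisfies
\[
c_Y(\NN)\le d^{-c}\,c_Y(X).
\]
In particular, $\delta_{X\hookrightarrow Y}(\ve)\le\exp(-d^c)$ whenever $0<\ve<1-d^{-c}$.
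\end{maintheorem}

For uniformly convex targets, a single exponential is the correct order. Recall that $Y$ has \emph{martingale cotype} $p\in[2,\infty)$ with constant $K\ge1$ if every $Y$-valued martingale $M_0,\dots,M_J$ in $L^p$ satisfies
\begin{equation}\label{e:cotype}
\sum_{j<J}\E\|M_{j+1}-M_j\|^p\le K^p\,\E\|M_J\|^p.
\end{equation}
By Pisier's theorem \cite{Pi}, every uniformly convex space has martingale cotype $p$ for some finite $p$, and $L_p$ has martingale cotype $p$ when $2\le p<\infty$.

\begin{maintheorem}\label{t:B}
Let $\dim X=d$, and let $Y$ be an infinite dimensional Banach space satisfying \eqref{e:cotype}. Then, with $C$ an absolute constant,
\[
\delta_{X\hookrightarrow Y}(\ve)\ge\exp\big(-(CKd^{3/2}/\ve)^{p+1}\big)\quad\text{for }0<\ve<1.
\]
\end{maintheorem}

The second modulus originates in the work of Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}. Let $r^{X\to Y}(\ve)$ be the supremum of those $r\ge0$ such that every $1$-Lipschitz $f:B_X\to Y$ has $\Omega_f^\infty(x,\rho)\le\ve$ for some ball $B(x,\rho)\subset B_X$ with $\rho\ge r$.

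\begin{theorem}[Hyt\"onen and Naor \cite{HN}]\label{t:HN}
If $\dim X=d$ and $Y$ is uniformly convex, then $r^{X\to Y}(\ve)\ge\exp(-\ve^{-C(Y)d})$ for $0<\ve\le\frac12$.
\end{theorem}

Here both exponentials turn out to be necessary, even for Hilbert spaces.

\begin{maintheorem}\label{t:C}
For every sufficiently large $d$ there are $n$ and a map $f:\R^d\to\R^n$, which is $1$-Lipschitz for the Euclidean norms, such that
\[
\Omega_f^\infty(x,r)>10^{-6}\quad\text{for all $x\in\R^d$ and all $r\in[r_d,1]$},
\]
where $r_d=\exp(-\exp(d^{1/15}))$. In particular, $r^{\ell_2^d\to\ell_2}(10^{-6})\le r_d$.
\end{maintheorem}

\subsection{Remarks on Theorems \ref{t:A}, \ref{t:B} and \ref{t:C}}
If $p<\infty$, the space $Y$ in Theorem \ref{t:A} is isometric to a subspace of $L_p$. So the polynomial bound of \cite{GNS} does not pass from $L_p$ to its subspaces. The table gives the number of scales needed in the worst case, for $2<p<\infty$ and a small fixed $\ve$.
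\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|}
\hline
 & At least & At most\\ \hline
$\log(1/\delta_{X\hookrightarrow Y})$, $Y\subset L_p$ & $d^{c}$ (Theorem \ref{t:A}) & $d^{C}$ (Theorem \ref{t:B})\\ \hline
$\log(1/\delta_{X\hookrightarrow Y})$, $Y$ arbitrary & $d^{1/100}$ (Theorem \ref{t:A}) & $d^{Cd}$ (Theorem \ref{t:bourgain})\\ \hline
$\log(1/r^{\ell_2^d\to\ell_2})$ & $\exp(d^{1/15})$ (Theorem \ref{t:C}) & $e^{Cd}$ (Theorem \ref{t:HN})\\ \hline
\end{tabular}
\end{center}
We have not optimised the powers of $d$, and we do not know whether the second exponential in Theorem \ref{t:bourgain} is needed for arbitrary targets. Also, Theorem \ref{t:A} bounds a ratio of distortions. The embeddings that we construct have distortion growing like a power of $d$.

\subsection{Uniformly rectifiable sets}
Let $\beta_E^{d,\infty}(z,r)$ be the infimum, over affine $d$-planes $P$, of $r^{-1}\sup_{E\cap B(z,r)}\dist(\cdot,P)$. The weak geometric lemma \cite{DS} implies that each ball centered on a uniformly $d$-rectifiable set contains a ball of comparable radius where this coefficient is small. The ratio of the radii can be doubly exponential in a power of $d$.

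\begin{corollary}\label{c:graph}
For large $d$ there is a $d$-dimensional $1$-Lipschitz graph $E$ in a Euclidean space with $\beta_E^{d,\infty}(z,r)\ge10^{-8}$ for all $z\in E$ and $2r_d\le r\le2$.
\end{corollary}

\subsection{Remarks on the literature}
The closest earlier works are \cite{GNS} and \cite{LN}. To our knowledge, the previous upper bounds for $\delta_{X\hookrightarrow Y}(\ve)$ were polynomial in $1/d$ (see \cite{GNS}), and those for $r^{\ell_2^d\to\ell_2}(\ve)$ were singly exponential in $d$ (see \cite{LN}, whose examples are of the kind given above).

Li and Naor \cite{LN} bounded the first modulus from below in terms of the second. Theorem \ref{t:C} shows that this route cannot give Theorem \ref{t:B}. Our proof of Theorem \ref{t:B} is close in spirit to Bourgain's argument and to the vector valued Dorronsoro inequalities of \cite{HLN,HN}. The gain comes from using an averaged approximation directly, without converting it into a uniform one.

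For quantitative differentiation in metric spaces see \cite{AS,Hy}. In fixed dimension, Merlo \cite{Me} has recently proved the conjecture of David and Semmes that affine approximability of Lipschitz functions forces an Ahlfors regular set to be uniformly rectifiable.

\subsection{Overview of the proofs}
The kernel of a linear map $\R^N\to\R^{N-w}$ contains a vector $x\ne0$ with $\|x\|_\infty\ge\sqrt{w/N}\,\|x\|_2$. For Theorem \ref{t:A} we build a Lipschitz map between the same spaces which does better over $J$ dyadic scales, where $J\ll w$. At those scales, all chords of its fibers satisfy $\|x-x'\|_\infty\lesssim\sqrt{J/N}\,\|x-x'\|_2$. The map is triangular. Along a fiber, a small difference in one block of coordinates is amplified in the next block, until it crosses a threshold and forces many coordinates to differ. The Lipschitz constant is a power of $w$, and it becomes irrelevant after taking a product of many copies.

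Moving information between blocks as the scale changes is reminiscent of Ribe's construction \cite{R2}. The amplifying map is a torus immersed with codimension one, built by a doubling recursion like the one used by Gromov \cite{Gr}. The threshold is detected by the random Fourier features of Rahimi and Recht \cite{RR}.

For Theorem \ref{t:B} we smooth an embedding of the net at a sequence of scales. The derivatives form a martingale, and we stop at a scale where its increment is small.

For Theorem \ref{t:C} we add bumps at successive scales, with at least one in every ball of the current scale. Each bump increases the derivative in one direction. We pay for this by compressing slightly in many other directions, so that two Schatten norms of the derivative stay bounded for exponentially many steps. This was suggested by the role of the divergence in an example of Preiss and Ti\v ser \cite{PT}.

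\subsection{Structure of the paper}
Sections \ref{s:notation} and \ref{s:prelim} contain notation and standard facts. Parts 1, 2 and 3 prove Theorems \ref{t:A}, \ref{t:B} and \ref{t:C}, respectively, and can be read independently. In Parts 1 and 3 we first deduce the theorem from a main lemma, and then prove the lemma.

\section{Notation}\label{s:notation}
The implicit constant in $a\lesssim b$ is absolute; in particular it never depends on a dimension. The ball $B(x,r)$ is open, and $\bB$ is the closed Euclidean unit ball. We use $|\cdot|$ both for the Euclidean norm and for volume. The differential of $f$ is $\nabla f$. Linear maps carry the operator norm, and $A^*$ is the adjoint of $A$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\section{Preliminaries: Euclidean subspaces, averages and traces}\label{s:prelim}

The first lemma rests on the classical bound for Euclidean subspaces of $\ell_p^d$; see \cite{FLM}.

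\begin{lemma}\label{l:linear}
Let $2<p\le\infty$, $1\le k<d$ and $Y=\ell_p^{d-k}\oplus_p\ell_2$. Then $c_Y(\ell_p^d)\gtrsim k^{1/2}d^{-1/p}(\log d)^{-1/2}$.
\end{lemma}

\begin{proof}
Since $Y$ is isomorphic to a Hilbert space, an embedding with distortion $D$ has a point of differentiability. Rescaling the differential gives a linear map $T=(T_1,T_2)$ with $\|Tx\|\le\|x\|_p\le D\|Tx\|$. Take a $k$-dimensional subspace of $\ker T_1$, equip it with the Euclidean norm $\|T_2x\|_2$, and let $G$ be a standard Gaussian vector in it. Each of the $d$ coordinates of $G$ is a centered Gaussian with variance at most $D^2$. Hence
\[
k\le\E\|G\|_p^2\le d^{2/p}\,\E\|G\|_\infty^2\lesssim d^{2/p}D^2\log d.\qedhere
\]
\end{proof}

The next lemma is essentially due to Begun \cite{Be}.

\begin{lemma}\label{l:begun}
Let $f_0:B_X\to Y$ be a Borel map with finitely many values, such that $\|f_0(x)-f_0(y)\|\le\|x-y\|+2\delta$. For $0<t<1$, the map $F(x)=\fint_{x+tB_X}f_0$ is $(1+d\delta/t)$-Lipschitz on $(1-t)B_X$.
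\end{lemma}

\begin{proof}
Put $B=tB_X$. Let $\|a\|=1$, $h>0$ and $x,x+ha\in(1-t)B_X$. Write points as $z+sa$, with $z$ in a hyperplane transverse to $a$, and normalise volume to be $dz\,ds$. Then $B=\{z+sa:z\in P,\ s_-(z)\le s\le s_+(z)\}$, where $P$ is the projection of $B$. With $\phi(s)=f_0(x+z+sa)$,
\[
\int_{s_-}^{s_+}\big(\phi(s+h)-\phi(s)\big)\,ds=\int_0^h\big(\phi(s_++s)-\phi(s_-+s)\big)\,ds,
\]
which has norm at most $h(s_+-s_-+2\delta)$. Integration in $z$ gives
\[
\|F(x+ha)-F(x)\|\le h(1+2\delta|P|/|B|).
\]
Finally, $|B|+2s|P|=|B+[-s,s]a|\le(1+s/t)^d|B|$ for $s>0$. Letting $s\to0$ gives $2|P|\le d|B|/t$.
\end{proof}

We also need two facts about positive semidefinite matrices $Q,R$ and integers $\nu\ge1$. By the min-max principle, $\tr Q^\nu$ is monotone in $Q$. Differentiating $s\mapsto\tr(Q+sR)^\nu$ gives
\begin{equation}\label{e:trace}
\tr(Q+R)^\nu\le\tr Q^\nu+\nu\,(\|Q\|+\tr R)^{\nu-1}\tr R.
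\end{equation}

\part{Proof of Theorem \ref{t:A}. Polynomial nets do not suffice}

\section{Proof of Theorem \ref{t:A} via a recovery inequality}

\begin{mainlemma}\label{l:main-A}
Let $1\le J\le w$ be integers, and put
\[
\Lambda=8w,\qquad S=\lceil300\,w\log(33\Lambda^5)\rceil.
\]
There are an integer $N$ with $w<N\le3SJ$ and a $2\Lambda^5$-Lipschitz map $g:\ell_\infty^N\to\ell_\infty^{N-w}$ such that, whenever $\|x-x'\|_\infty\le2$,
\begin{equation}\label{e:recovery}
\|x-x'\|_\infty\le6\Lambda^4\|g(x)-g(x')\|_\infty+\frac{16}{\sqrt S}\|x-x'\|_2+8\cdot2^{-J}.
\end{equation}
\end{mainlemma}

\begin{proof}[Proof of Theorem \ref{t:A}]
Put $\alpha=\frac12-\frac1p$, and apply Main Lemma \ref{l:main-A} with
\[
w=\lfloor d^{\alpha/12}\rfloor,\qquad J=\lfloor w^{\alpha/2}\rfloor.
\]
Throughout, $d$ is large in terms of $p$. In particular $N\le3SJ\le w^2\le d/2$. Let $M=\lfloor d/N\rfloor$ and $k=Mw$, so that $dw/(2N)\le k<d$.

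Write $x\in\R^d$ as $(x^0,x^1,\dots,x^M)$, where $x^1,\dots,x^M\in\R^N$ and $x^0$ contains the remaining coordinates. Define
\[
G(x)=\big(x^0,g(x^1),\dots,g(x^M)\big)\in\R^{d-k},\qquad
f(x)=\big(\Lambda^4G(x),\,S^{-1/2}x\big)\in Y.
\]
The map $\Lambda^4G:\ell_p^d\to\ell_p^{d-k}$ has Lipschitz constant at most
\[
2\Lambda^9N^{1/p}\le2\cdot8^9w^{10}\le w^{11}\le S^{-1/2}d^\alpha.
\]
Since $\|x\|_2\le d^\alpha\|x\|_p$, it follows that $\Lip(f)\le2S^{-1/2}d^\alpha$.

Let $x,y\in B_X$. Apply \eqref{e:recovery} to each of the blocks $1,\dots,M$, using $\|\cdot\|_p\le N^{1/p}\|\cdot\|_\infty$ on $\R^N$, and take the $\ell_p$ norm over all blocks. Because $p\ge2$, the $\ell_p$ norm of the sequence $(\|x^i-y^i\|_2)_i$ is at most $\|x-y\|_2$. We obtain
\begin{align*}
\|x-y\|_p&\le N^{1/p}\Big(6\Lambda^4\|G(x)-G(y)\|_p+\frac{16}{\sqrt S}\|x-y\|_2\Big)+8d^{1/p}2^{-J}\\
&\le22N^{1/p}\|f(x)-f(y)\|_Y+8d^{1/p}2^{-J}.
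\end{align*}
Now $J\ge\frac12d^{\alpha^2/24}$ and $c=\alpha^2/25$, so the last term is at most $\frac12\exp(-d^c)$. It can therefore be absorbed on the left when $x,y$ are distinct points of $\NN$. Thus
\[
c_Y(\NN)\le88N^{1/p}S^{-1/2}d^\alpha.
\]

On the other hand, Lemma \ref{l:linear} gives $c_Y(X)\gtrsim d^\alpha(w/N)^{1/2}(\log d)^{-1/2}$. Using $N\le3SJ$ and $S\lesssim w\log d$, we conclude that
\[
\frac{c_Y(X)}{c_Y(\NN)}\gtrsim\frac{(wS)^{1/2}}{N^{1-\alpha}\sqrt{\log d}}
\gtrsim\frac{w^{1/2}S^{\alpha-1/2}}{J\sqrt{\log d}}
\gtrsim\frac{w^{\alpha/2}}{\log d}\gtrsim\frac{d^{\alpha^2/24}}{\log d}.
\]
So the ratio exceeds $d^c$ for large $d$.
\end{proof}

\section{Proof of Main Lemma \ref{l:main-A}: the stopping time argument}

Let $w,\Lambda,S$ be as in Main Lemma \ref{l:main-A}. We use two auxiliary maps, which are constructed in Section \ref{s:aux}.

\begin{lemma}\label{l:torus}
For $w\le m<2w$ there is $\Phi:\R^m\to\R^{m+1}$ such that
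\begin{align*}
\|\Phi(u)-\Phi(u')\|_\infty&\le\min\{\tfrac12,\Lambda^4\|u-u'\|_\infty\}&&\text{for all }u,u',\\
\|\Phi(u)-\Phi(u')\|_\infty&\ge\Lambda\|u-u'\|_\infty&&\text{if }\|u-u'\|_\infty\le\Lambda^{-4}.
\end{align*}
\end{lemma}

\begin{lemma}\label{l:fourier}
For $w\le m<2w$ there is $F:\R^m\to\R^{2S}$ such that
\begin{align*}
\|F(u)-F(u')\|_\infty&\le\min\{2,\Lambda^5\|u-u'\|_\infty\}&&\text{for all }u,u',\\
\|F(u)-F(u')\|_2&\ge\sqrt S&&\text{if }\Lambda^{-4}\le\|u-u'\|_\infty\le2.
\end{align*}
\end{lemma}

\subsection{Definition of $g$}
For $0\le j<J$, let $\Phi_j,F_j$ be these maps with $m=w+j$. Put $\rho_j=2^{-j}$ for all $j$. The points of $\R^N$ will be the tuples
\[
x=(u_0,\dots,u_J,\ y_0,\dots,y_{J-1}),\qquad u_j\in\R^{w+j},\quad y_j\in\R^{2S}.
\]
Thus $w<N\le2w(J+1)+2SJ\le3SJ$. Define
\[
g(x)=\Big(u_{j+1}-\rho_j\Phi_j(u_j/\rho_j),\ \ y_j-\rho_jF_j(u_j/\rho_j)\Big)_{0\le j<J}.
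\]
There is one component for each coordinate of $x$ outside the block $u_0$, so $g$ takes values in $\R^{N-w}$. Its Lipschitz constant is at most $1+\Lambda^5\le2\Lambda^5$.

\subsection{Proof of \eqref{e:recovery}}
Fix $x,x'$ with $t:=\|x-x'\|_\infty\le2$, and set
\[
\mu=\|g(x)-g(x')\|_\infty,\qquad a_j=\|u_j-u_j'\|_\infty,\qquad b_j=\|y_j-y_j'\|_\infty.
\]
We may assume that
\begin{equation}\label{e:assume}
t>6\Lambda^4\mu\quad\text{and}\quad t>8\rho_J.
\end{equation}
For $0\le j<J$, the two lemmas give
\begin{align}
a_{j+1}&\le\rho_{j+1}+\mu,\label{e:a}\\
b_j&\le\min\{2\rho_j,\Lambda^5a_j\}+\mu,\label{e:b}\\
\Lambda a_j&\le a_{j+1}+\mu\qquad\text{if }a_j\le\Lambda^{-4}\rho_j.\label{e:expand}
\end{align}
Let $s$ be the first index $j<J$ with $a_j>\Lambda^{-4}\rho_j$, and let $s=J$ if there is none. We claim that
\begin{equation}\label{e:stop}
t\le8\rho_s.
\end{equation}

This is clear if $s=0$, so let $s\ge1$. We have $a_{s-1}\le\Lambda^{-4}\rho_{s-1}$, and \eqref{e:expand} applies to every $j<s$. Since $\Lambda\ge2$, backward induction gives
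\[
a_j\le\Lambda^{-4}\rho_{s-1}+\mu\qquad\text{for }j\le s-1.
\]
For $j\le s-2$, this bound, \eqref{e:b} and \eqref{e:expand} yield
\[
b_j\le\Lambda^4(a_{j+1}+\mu)+\mu\le\rho_{s-1}+3\Lambda^4\mu.
\]
The remaining blocks satisfy $a_j\le\rho_s+\mu$ for $j\ge s$, by \eqref{e:a}, and $b_j\le4\rho_s+\mu$ for $j\ge s-1$, by \eqref{e:b}. Since $t$ is the largest of the numbers $a_j,b_j$, we get
\[
t\le4\rho_s+3\Lambda^4\mu\le4\rho_s+t/2.
\]
This proves \eqref{e:stop}.

By \eqref{e:assume} and \eqref{e:stop}, $s<J$ and $\mu\le\rho_s/4$. Hence $\Lambda^{-4}<a_s/\rho_s\le2$. Here the upper bound follows from \eqref{e:a} if $s\ge1$, and from $t\le2$ if $s=0$. The lower bound in Lemma \ref{l:fourier} now gives
\[
\|x-x'\|_2\ge\|y_s-y_s'\|_2\ge\sqrt S\,\rho_s-\sqrt{2S}\,\mu\ge\tfrac12\sqrt S\,\rho_s\ge\tfrac1{16}\sqrt S\,t.
\]
This proves \eqref{e:recovery}.\qed

\section{Construction of the two auxiliary maps}\label{s:aux}

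\begin{proof}[Proof of Lemma \ref{l:torus}]
Regard $\{1,\dots,2m+1\}$ as a binary tree in which each $v\le m$ has children $2v$ and $2v+1$. Its leaves are $m+1,\dots,2m+1$, and its height $h$ satisfies $2^h\le2m+1\le4w$. Given $\theta\in\R^m$, set $r_1=2$ and, for $1\le v\le m$,
\[
r_{2v}=2+\tfrac13r_v\cos\theta_v,\qquad r_{2v+1}=2+\tfrac13r_v\sin\theta_v.
\]
By induction, every $r_v$ lies in $[1,3]$. Put $\Theta(\theta)=(r_{m+1},\dots,r_{2m+1})$.

Let $\Delta$ denote the difference between the values at two points $\theta,\theta'$. If $v'$ is a child of $v$, then $|\Delta r_{v'}|\le\frac13|\Delta r_v|+|\Delta\theta_v|$. Hence
\[
\|\Delta\Theta\|_\infty\le\min\{2,\tfrac32\|\Delta\theta\|_\infty\}.
\]
For the lower bound, note that $z_v:=r_ve^{i\theta_v}=3(r_{2v}-2)+3i(r_{2v+1}-2)$, so
\[
|\Delta r_v|\le|\Delta z_v|\le5\max\{|\Delta r_{2v}|,|\Delta r_{2v+1}|\}.
\]
Iterating down to the leaves gives $|\Delta z_v|\le5^h\|\Delta\Theta\|_\infty\le(4w)^3\|\Delta\Theta\|_\infty$. Both values of $r_v$ are at least $1$, so $|\Delta z_v|\ge|\Delta e^{i\theta_v}|\ge\frac12|\Delta\theta_v|$ when $|\Delta\theta_v|\le1$. Therefore
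\[
\|\Delta\theta\|_\infty\le\tfrac14\Lambda^3\|\Delta\Theta\|_\infty\qquad\text{if }\|\Delta\theta\|_\infty\le1.
\]
The map $\Phi(u)=\frac14\Theta(\Lambda^4u)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:fourier}]
Let $\omega_1,\dots,\omega_S$ be independent and uniformly distributed in $[-4\Lambda^4,4\Lambda^4]^m$. Put
\[
F(u)=\big(\cos\langle\omega_i,u\rangle,\ \sin\langle\omega_i,u\rangle\big)_{i\le S},\qquad
\phi(v)=\frac1S\sum_{i\le S}\cos\langle\omega_i,v\rangle.
\]
Since $\|\omega_i\|_1\le\Lambda^5$, the upper bound holds, and $\phi$ is $\Lambda^5$-Lipschitz on $\ell_\infty^m$. Also $\|F(u)-F(u')\|_2^2=2S(1-\phi(u-u'))$. So it suffices to arrange that $\phi\le\frac12$ on $V=\{v:\Lambda^{-4}\le\|v\|_\infty\le2\}$.

For $v\in V$,
\[
\E\phi(v)=\prod_{l\le m}\frac{\sin(4\Lambda^4v_l)}{4\Lambda^4v_l}\le\frac14.
\]
By Hoeffding's inequality, $\phi(v)>\frac38$ with probability at most $e^{-S/128}$. A $(8\Lambda^5)^{-1}$-net of $V$ has at most $(33\Lambda^5)^{2w}<e^{S/128}$ points. Thus, with positive probability, $\phi\le\frac38$ on the net, and then $\phi\le\frac12$ on $V$.
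\end{proof}

\part{Proof of Theorem \ref{t:B}. One exponential suffices for uniformly convex targets}

\section{Proof of Theorem \ref{t:B} via a square function estimate}

Let $\delta=\exp(-(CKd^{3/2}/\ve)^{p+1})$, and let $\NN$ be a $\delta$-net of $B_X$. The theorems of John and Dvoretzky give $c_Y(\NN)\le c_Y(X)\le\sqrt d$. Fix $D$ with $c_Y(\NN)<D\le2\sqrt d$, and a map $f:\NN\to Y$ with
\[
D^{-1}\|x-y\|\le\|f(x)-f(y)\|\le\|x-y\|.
\]
It suffices to find a linear map $X\to Y$ with distortion at most $D/(1-\ve)$.

Composing $f$ with a Borel choice of nearest point in $\NN$, we get a map $f_0:B_X\to Y$ with finitely many values such that
\begin{equation}\label{e:coarse}
D^{-1}\|x-y\|-2\delta\le\|f_0(x)-f_0(y)\|\le\|x-y\|+2\delta.
\end{equation}
Set
\[
\eta=\frac\ve4,\qquad\lambda=\frac{\eta^2}{10Dd},\qquad t_j=\frac{\lambda^j}4,\qquad J=\Big\lceil\Big(\frac{2KDd}\eta\Big)^p\Big\rceil.
\]
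Then $\sum_jt_j\le\frac12$. If the absolute constant $C$ is large enough, we also have $\delta\le\lambda t_J$.

\subsection{The square function estimate}
Let $U_0,\dots,U_J$ be independent and uniformly distributed in $B_X$. For $0\le j\le J$ and $\|x\|<1-\sum_{i=j}^Jt_i$, put
\[
F_j(x)=\E f_0\Big(x+\sum_{i=j}^Jt_iU_i\Big).
\]
These maps take values in a finite dimensional subspace of $Y$. By Lemma \ref{l:begun}, $F_J$ is $(1+\eta)$-Lipschitz. For $j<J$, the map $F_j$ is an average of $F_{j+1}$ over balls. It is therefore $C^1$, with $\nabla F_j(x)=\E\nabla F_{j+1}(x+t_jU_j)$. Consequently
\[
M_j=\nabla F_j(Z_j),\qquad Z_j=\sum_{i<j}t_iU_i,\qquad 0\le j\le J,
\]
is a martingale of operators of norm at most $1+\eta\le2$.

Let $e_1,\dots,e_d$ be an Auerbach basis of $X$, so that $\|T\|\le\sum_i\|Te_i\|$ for every linear $T:X\to Y$. Applying \eqref{e:cotype} to each martingale $(M_je_i)_j$ gives
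\begin{equation}\label{e:square}
\sum_{j<J}\E\|M_{j+1}-M_j\|^p\le(2Kd)^p.
\end{equation}

\subsection{Choice of the linear map}
By \eqref{e:square} and the definition of $J$, some $j<J$ has $\E\|M_{j+1}-M_j\|\le\eta/D$. Hence there is a value $z$ of $Z_j$ such that $T=\nabla F_j(z)$ and $B=z+t_jB_X$ satisfy
\begin{equation}\label{e:close}
\fint_B\|\nabla F_{j+1}(y)-T\|\,dy\le\frac\eta D.
\end{equation}
By \eqref{e:coarse}, $\|F_{j+1}-f_0\|\le2t_{j+1}+2\delta\le4t_{j+1}$ on $B$. Let $\|a\|=1$ and $h=\eta t_j/d$. For $y\in B':=z+(t_j-h)B_X$, the lower bound in \eqref{e:coarse} gives
\[
\|F_{j+1}(y+ha)-F_{j+1}(y)\|\ge\frac hD-10t_{j+1}=(1-\eta)\frac hD.
\]
For almost every such $y$, the left side is at most $\int_0^h\|\nabla F_{j+1}(y+sa)a\|\,ds$. Integrate over $B'$, and use $|B'|=(1-\eta/d)^d|B|\ge(1-\eta)|B|$ and \eqref{e:close}. This yields
\[
\frac{(1-\eta)^2}D\le\fint_B\|\nabla F_{j+1}(y)a\|\,dy\le\|Ta\|+\frac\eta D.
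\]
Thus $(1-3\eta)/D\le\|Ta\|\le1+\eta$ for every unit vector $a$. The distortion of $T$ is at most $D/(1-4\eta)=D/(1-\ve)$, as required.\qed

\part{Proof of Theorem \ref{t:C}. Uniform approximation needs two exponentials}

\section{Proof of Theorem \ref{t:C} via a perturbation lemma}

In this part all spaces are Euclidean, and $\nu$ is an integer larger than an absolute constant. Set
\[
m=\nu^{13},\qquad H=\nu^{11},\qquad\gamma=\tfrac1{100}.
\]
For a linear map $A$ defined on $\R^m$, put
\[
\Psi_1(A)=\tr A^*A,\qquad\Psi_\nu(A)=\tr(A^*A)^\nu.
\]
Note that $\Psi_\nu(A)\le1$ implies $\|A\|\le1$. For a subspace $W\subset\R^m$, let $K_W=\bB+(W\cap2^\nu\bB)$.

\begin{mainlemma}\label{l:main-C}
Let $A:\R^m\to\R^n$ be linear, with $\Psi_1(A)\le2H$ and $\Psi_\nu(A)\le1$. Let $e$ be a unit vector orthogonal to $A(\R^m)$. There are a subspace $W\subset\R^m$ with $\dim W\le9H$ and a smooth map $\psi:\R^m\to A(\R^m)+\R e$ such that:
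\begin{enumerate}
\item $\psi$ is supported in $K_W$, $|\psi|\le2\gamma$, and $\Lip(\nabla\psi)\le C_0$ for an absolute constant $C_0$;
\item $\psi(0)=\gamma e$, and $\psi(v)=0$ for every unit vector $v\perp W$;
\item for every $x\in\R^m$,
\begin{align*}
\Psi_1(A+\nabla\psi(x))&\le\max\{\Psi_1(A),H+1\}+2\nu2^{-\nu},\\
\Psi_\nu(A+\nabla\psi(x))&\le\Psi_\nu(A)+2\nu2^{-\nu}.
\end{align*}
\end{enumerate}
\end{mainlemma}

\begin{lemma}\label{l:packing}
Partition $\R^m$ into a grid of half-open cubes $I$ of side $10\cdot2^\nu$. Assign to each $I$ a subspace $W_I$ of dimension at most $9H$. Then there are points $a_i$ and cubes $I_i$, with $\dist(a_i,I_i)\le200$, such that the sets $a_i+K_{W_{I_i}}$ form a disjoint, locally finite family, and every point of $\R^m$ is within distance $400$ of some $a_i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:C}]
Put
\[
\eta=3\nu2^{-\nu},\qquad T=\lfloor1/\eta\rfloor,\qquad\sigma=2^{-3\nu},\qquad\rho_t=2^{-10}\sigma^{t-1}.
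\]
Let $e_1,\dots,e_T$ be the standard basis of $\R^T$.

\medskip\noindent\emph{Step 1: the iteration.} We construct smooth maps $h_t$ from $\R^m$ to the span of $e_1,\dots,e_t$, for $0\le t\le T$, such that everywhere
\begin{equation}\label{e:induction}
\Psi_1(\nabla h_t)\le H+1+t\eta,\qquad\Psi_\nu(\nabla h_t)\le t\eta,\qquad\Lip(\nabla h_t)\le2C_0/\rho_t.
\end{equation}
Start with $h_0=0$, and suppose that $h_{t-1}$ is given. For each grid cube $I$, with center $x_I$, apply Main Lemma \ref{l:main-C} to $A_I=\nabla h_{t-1}(\rho_tx_I)$ and $e=e_t$. This gives $W_I$ and $\psi_I$. Take $a_i,I_i$ from Lemma \ref{l:packing}, and set
\[
h_t(x)=h_{t-1}(x)+\rho_t\sum_i\psi_{I_i}(x/\rho_t-a_i).
\]
The summands have disjoint supports, so $\Lip(\nabla h_t)\le2C_0/\rho_{t-1}+C_0/\rho_t\le2C_0/\rho_t$. Outside these supports, the other two bounds in \eqref{e:induction} are inherited from $h_{t-1}$.

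Let $x$ lie in the support of the $i$-th summand, and write $I=I_i$. Then $|x-\rho_tx_I|\le10\sqrt m\,2^\nu\rho_t$. Hence $\nabla h_t(x)$ differs from $A':=A_I+\nabla\psi_I(x/\rho_t-a_i)$ by at most $\zeta:=20C_0\sqrt m\,4^{-\nu}$ in norm, and their singular values differ by at most $\zeta$. By (3), $\Psi_\nu(A')\le t\eta\le1$, so $\|A'\|\le1$. Passing from $A'$ to $\nabla h_t(x)$ therefore changes $\Psi_1$ and $\Psi_\nu$ by at most
\[
2\nu m(1+\zeta)^{2\nu}\zeta\le2^{-\nu}.
\]
Together with (3), this proves \eqref{e:induction}. In particular, $h:=h_T$ is $1$-Lipschitz.

\medskip\noindent\emph{Step 2: each generation gives a bad scale.} We claim that
\begin{equation}\label{e:bad}
\Omega_h^\infty(x,r)>10^{-6}\quad\text{for $x\in\R^m$, $1\le t\le T$ and $\tfrac12\sigma^{t-1}\le r\le\sigma^{t-1}$.}
\end{equation}
Indeed, $512\rho_t\le r\le1024\rho_t$. So $B(x,r)$ contains three points $\rho_ta_i$ and $\rho_t(a_i\pm v)$, where $a_i$ belongs to generation $t$ and $v\perp W_{I_i}$ is a unit vector. By (2) and the disjointness in Lemma \ref{l:packing}, $\langle h_t,e_t\rangle$ equals $\gamma\rho_t$ at the first point and vanishes at the other two. Any affine function thus differs from it by at least $\gamma\rho_t/2$ at one of the three points. Also
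\[
|h-h_t|\le2\gamma\sum_{s>t}\rho_s\le\gamma\rho_t/4.
\]
Hence $\Omega_h^\infty(x,r)\ge\gamma/4096>10^{-6}$.

\medskip\noindent\emph{Step 3: the intermediate scales.} Given $d$, let $\nu=\lfloor(d/3)^{1/14}\rfloor$, so that $3\nu m\le d$. Let $x^0,\dots,x^{3\nu-1}\in\R^m$ be disjoint blocks of coordinates of $x\in\R^d$, and put
\[
f(x)=\big(2^{-j}h(2^jx^j)\big)_{0\le j<3\nu}.
\]
This map is $1$-Lipschitz. Varying only $x^j$ and using \eqref{e:bad} for the $j$-th component, we get $\Omega_f^\infty(x,r)>10^{-6}$ whenever $2^{-j-1}\sigma^{t-1}\le r\le2^{-j}\sigma^{t-1}$. These intervals cover $[\sigma^T,1]$. Finally $3\nu T\ge2^{\nu-1}$, so $\sigma^T\le r_d$ for large $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:graph}]
Let $E$ be the graph of the map $f$ in Theorem \ref{t:C}. Suppose that $\beta_E^{d,\infty}(z,2r)<\epsilon:=10^{-8}$ for some $r\in[r_d,1]$. Translate so that $z=0$. Then $E\cap B(0,2r)$ lies within $4\epsilon r$ of a $d$-dimensional linear subspace $P$. Let $\pi:P\to\R^d$ be the coordinate projection.

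For a unit vector $\xi\in\R^d$, the orthogonal projection $y$ of $(r\xi/2,f(r\xi/2))$ onto $P$ satisfies $|y|\le r/\sqrt2$ and $\langle\pi y,\xi\rangle\ge r/4$. So $|\pi^*\xi|\ge\frac13$, and $P$ is the graph of a linear map $A$ with $\|A\|\le3$. It follows that $|f(x)-Ax|\le16\epsilon r$ for $|x|<r$, contrary to Theorem \ref{t:C}.
\end{proof}

\section{Proof of Main Lemma \ref{l:main-C}}

\subsection{Construction of the bump}
Let $Q=A^*A$. Its eigenvalues lie in $[0,1]$. We split an orthonormal basis of eigenvectors into three groups, which span subspaces $E_1,E_2,E_3$. We write $P_i$ for the orthogonal projection onto $E_i$, and $Q_i$ for the restriction of $Q$ to $E_i$.

If $\tr Q\le H$, let $E_2=\{0\}$. Suppose that $\tr Q>H$. The eigenvalues below $1/(2\nu^2)$ contribute at most $H/2$ to the trace, so at least $H/2$ eigenvalues lie in $[1/(2\nu^2),1]$. This interval is covered by at most $1+\nu\log(2\nu^2)\le\nu^2/2$ intervals $[(1-\frac1\nu)\lambda,\lambda]$ with $1/(2\nu^2)\le\lambda\le1$. One of them contains at least $\nu^9$ eigenvalues. Fix its right endpoint $\lambda$, and let $E_2$ be spanned by $\nu^9$ of the corresponding eigenvectors. Then
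\begin{equation}\label{e:cluster}
\|Q_2\|\le\lambda,\qquad\tr Q_2\ge\tfrac14\nu^7,\qquad\tr Q_2^\nu\ge\tfrac14\nu^9\lambda^\nu\ge\tfrac18\nu^7\lambda^{\nu-1}.
\end{equation}

In both cases, let $E_3$ be spanned by the remaining eigenvectors with eigenvalue larger than $\frac14$, and $E_1$ by all the rest. Then $\|Q_1\|\le\frac14$, and $W:=E_2\oplus E_3$ has dimension at most $\nu^9+8H\le9H$.

Let $u(y)=\exp(1-\frac1{1-|y|^2})$ for $|y|<1$, and $u(y)=0$ otherwise. Its Hessian is bounded in operator norm by an absolute constant. With $s=(1-|y|^2)^{-1}$ we have $u=e^{1-s}$ and $|\nabla u|\le2s^2e^{1-s}$. Considering separately $s\le\nu$ and $s>\nu$, we find
\begin{equation}\label{e:profile}
|\nabla u|\le\min\{3,\ 2\nu^2u+2^{-\nu}\}.
\end{equation}
Define
\[
L=P_1+\nu^{-2}P_2+2^{-\nu}P_3,\qquad\psi(x)=\gamma\,u(Lx)\,\big(e-\nu^{-4}AP_2x\big).
\]
The support of $\psi$ lies in $\{|Lx|\le1\}\subset K_W$, and there $|P_2x|\le\nu^2$. Since $\|L\|\le1$ and $\|A\|\le1$, properties (1) and (2) follow.

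\subsection{A block diagonal bound}
Property (3) is trivial where $|Lx|>1$, so fix $x$ with $|Lx|\le1$. Write
\[
\varphi=u(Lx),\qquad\beta=|(\nabla u)(Lx)|,\qquad\theta=\gamma\nu^{-4}\varphi,\qquad z=e-\nu^{-4}AP_2x.
\]
The gradient of $u\circ L$ at $x$ is $\beta v$, where $v=v_1+\nu^{-2}v_2+2^{-\nu}v_3$ with $v_i\in E_i$ and $|v_i|\le1$. Thus $A':=A+\nabla\psi(x)$ is given by
\[
A'\xi=A_\theta\xi+\gamma\beta\langle v,\xi\rangle z,\qquad A_\theta=A-\theta AP_2.
\]
Since $A^*e=0$, we have $A_\theta^*z=-\nu^{-4}(1-\theta)QP_2x=\nu^{-2}v_0$ for some $v_0\in E_2$ with $|v_0|\le1$. Also $\gamma\beta|z|^2\le6\gamma\le1$. Expanding the square gives
\[
|A'\xi|^2\le|A_\theta\xi|^2+\gamma\beta\big(\nu^{-4}\langle v_0,\xi\rangle^2+2\langle v,\xi\rangle^2\big).
\]
Moreover $\langle v,\xi\rangle^2\le3\big(\langle v_1,\xi\rangle^2+\nu^{-4}\langle v_2,\xi\rangle^2+4^{-\nu}\langle v_3,\xi\rangle^2\big)$, and $(1-\theta)^2\le1-\theta$. Therefore
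\begin{equation}\label{e:blocks}
(A')^*A'\le(Q_1+R_1)\oplus\big((1-\theta)Q_2+R_2\big)\oplus(Q_3+R_3),
\end{equation}
where $R_i\ge0$ acts on $E_i$ and
\[
\tr R_1\le6\gamma\beta,\qquad\tr R_2\le7\gamma\beta\nu^{-4},\qquad\tr R_3\le6\gamma\beta4^{-\nu}.
\]
The three traces add up to at most $7\gamma\beta\le\frac14$.

\subsection{Estimate for $\Psi_1$}
By \eqref{e:blocks}, $\Psi_1(A')\le\tr Q-\theta\tr Q_2+7\gamma\beta$. If $\tr Q\le H$, this is at most $H+1$. Otherwise \eqref{e:cluster} and \eqref{e:profile} give
\[
\Psi_1(A')-\Psi_1(A)\le\gamma\varphi\big(14\nu^2-\tfrac14\nu^3\big)+2^{-\nu}\le2^{-\nu}.
\]

\subsection{Estimate for $\Psi_\nu$}
We apply \eqref{e:trace} to each block in \eqref{e:blocks}. Since $\|Q_1\|+\tr R_1\le\frac12$,
\[
\tr(Q_1+R_1)^\nu-\tr Q_1^\nu\le\nu2^{-\nu}.
\]
Since $\|Q_3\|\le1$ and $\tr R_3\le4^{-\nu}$,
\[
\tr(Q_3+R_3)^\nu-\tr Q_3^\nu\le\nu(1+4^{-\nu})^\nu4^{-\nu}\le2^{-\nu}.
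\]
The second block is present only if $\tr Q>H$. In that case $\tr R_2\le\frac14\nu^{-4}\le\lambda/\nu$. By \eqref{e:cluster} and \eqref{e:profile},
\begin{align*}
\tr\big((1-\theta)Q_2+R_2\big)^\nu-\tr Q_2^\nu&\le-\theta\tr Q_2^\nu+3\nu\lambda^{\nu-1}\tr R_2\\
&\le\gamma\lambda^{\nu-1}\big(21\nu^{-3}\beta-\tfrac18\nu^3\varphi\big)\le2^{-\nu}.
\end{align*}
Adding the three estimates gives $\Psi_\nu(A')\le\Psi_\nu(A)+(\nu+2)2^{-\nu}$. This proves (3).\qed

\section{Proof of the packing lemma}

\begin{proof}[Proof of Lemma \ref{l:packing}]
Let $y_1,y_2,\dots$ be a $200$-net of $\R^m$. Let $I_i$ be the cube containing $y_i$, and write $K_i=K_{W_{I_i}}$. We choose $a_i\in B(y_i,200)$ one at a time, subject to
\[
a_i\notin a_j+K_i+K_j\qquad\text{for all }j<i.
\]
The sets $K_i$ are symmetric and uniformly bounded, so such a choice gives all the conclusions. It remains to show that $a_i$ exists.

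The set $K_i+K_j$ lies within distance $2$ of the ball of radius $2^{\nu+1}$ in $W_{I_i}+W_{I_j}$. This subspace has dimension at most $18H$. Hence $K_i+K_j$ is covered by at most $(5\cdot2^\nu)^{18H}\le2^m$ closed balls of radius $3$, and $|K_i+K_j|\le6^m|\bB|$.

Suppose that $a_j+K_i+K_j$ meets $B(y_i,200)$. Then
\[
y_j\in y_i+400\bB+K_i+K_j.
\]
In particular $|y_j-y_i|<5\cdot2^\nu$, which leaves at most $2^m$ possibilities for $I_j$. Once $I_j$ is fixed, so is $K_j$, and $y_j$ lies in one of $2^m$ closed balls of radius $403$. Each of these contains at most $6^m$ points of the net. There are therefore at most $24^m$ such indices $j$. Together they exclude a volume of at most $144^m|\bB|$, which is less than $|B(y_i,200)|$.
\end{proof}

\end{document}
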